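\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CG}{\mathcal G}
\newcommand{\CE}{\mathcal E}
\newcommand{\CD}{\mathcal D}
\newcommand{\CN}{\mathcal N}
\newcommand{\TT}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SU}{SU}
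\DeclareMathOperator{\SO}{SO}

\title{Expansion and diameter of generic warped cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vigolo proved that the level sets of a warped cone are expanders exactly when the action is expanding in measure. For a random $k$-tuple in a compact simple Lie group, this hypothesis is an open conjecture of Gamburd--Jakobson--Sarnak. We prove estimates that do not need it. For every $k\ge2$ and almost every $k$-tuple, the level set at height $t$ has Cheeger constant at least $(\log t)^{-2^{1-k}-o(1)}$, its subsets of size up to $\exp(c(\log t)^{1-2^{-k}})$ expand uniformly, and its diameter has the optimal order $\log t$.
\end{abstract}

\section{Introduction}

This paper studies the warped cones of random finitely generated subgroups of compact Lie groups. We show that their level sets have the diameter of expanders and miss the expansion inequality by at most a small power of a logarithm.

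\medskip
{\bf Warped cones and expanders.}
Let $G$ be a compact connected Lie group with simple Lie algebra, with Haar probability measure $\nu$ and a bi-invariant Riemannian distance $d_G$. Given $g_1,\dots,g_k\in G$, put $S=\{1,g_1^{\pm1},\dots,g_k^{\pm1}\}$ and $\Gamma=\langle S\rangle$. Up to uniform quasi-isometry, the level set at height $t$ of Roe's warped cone $\mathcal O_\Gamma(G)$ \cite{Roe} is the following graph $\CG_t$ of bounded degree (see \cite[Section 6]{Vig} and \cite{Saw}). Its vertices form a maximal $1/t$-separated subset of $G$, and $y,y'$ are adjacent if $d_G(sy,y')\le3/t$ for some $s\in S$. We write $\partial W$ for the exterior vertex boundary and $h(\CG_t)$ for the corresponding Cheeger constant.

The main result of Vigolo \cite{Vig} on warped cones is that the level sets are expanders if and only if the action is expanding in measure. Here this means that $\Gamma\curvearrowright G$ has a spectral gap. The equivalence has been extended to Banach spaces by Sawicki \cite{Saw} and to asymptotic expansion by Li, Vigolo and Zhang \cite{LVZ}. As observed in \cite[Theorem C]{Vig}, it turns the conjecture of \cite{GJS} into the following.

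\begin{conj}\label{conj}
For $k\ge2$ and almost every $k$-tuple, $\inf_t h(\CG_t)>0$.
\end{conj}

Dense subgroups with algebraic entries have a spectral gap \cite{BG,BdS}, and in $\SU(2)$ the tuples with a gap form a null or a conull set \cite{Fis,PS}. But no set of positive measure is known to satisfy the hypothesis of Vigolo's theorem. To our knowledge, the best bounds for a random tuple have been those that hold for every dense subgroup. Varj\'u \cite{Var} proved a gap of order $(\log t)^{-A}$ at scale $1/t$, where $A=A(G)\ge1$. Kuperberg's form of the Solovay--Kitaev theorem \cite{Kup} gives $\diam\CG_t=O((\log t)^{1.441})$. For $\SU(2)$, Yehuda \cite{Yeh} has lowered this exponent, though not to $1$.

\medskip
{\bf Results.}
We remove the spectral gap hypothesis for generic tuples, at the following price.

\begin{alphthm}\label{thm:A}
For $k\ge2$ and almost every $k$-tuple there is $c>0$ such that, for all large $t$,
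\[
 h(\CG_t)\ge\frac{c}{(\log t)^{2^{1-k}}\,\log\log t}.
\]
The same lower bound holds for the spectral gap of $S$ in every non-trivial irreducible representation of $G$ of dimension at most $t$.
\end{alphthm}

The exponent is $1/2$ for two generators and is halved by each further one. For small sets there is no loss.

\begin{alphthm}\label{thm:B}
For $k\ge2$ and almost every $k$-tuple there is $c>0$ such that, for all large $t$, every set $W$ of at most $\exp\big(c(\log t)^{1-2^{-k}}\big)$ vertices of $\CG_t$ satisfies $|\partial W|\ge c|W|$.
\end{alphthm}

The Diophantine estimate of Kaloshin and Rodnianski \cite{KR} corresponds to the exponent $1/2$ in place of $1-2^{-k}$. Finally, the prediction of Conjecture \ref{conj} for the diameter holds in full.

\begin{alphthm}\label{thm:C}
There is $C=C(G)$ such that, for $k\ge2$ and almost every $k$-tuple, the words of length at most $C\log t$ are $1/t$-dense in $G$ for all large $t$. In particular $\diam\CG_t\asymp\log t$.
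\end{alphthm}

Thus almost every pair of quantum gates, with inverses, approximates at the optimal rate. This rate was previously obtained from a spectral gap \cite{HRC}.

\begin{rmk}
We do not prove Conjecture \ref{conj}. Each halving of the exponent uses a new random parameter, and a $k$-tuple has only finitely many.
\end{rmk}

{\bf Methods.}
Moving one generator along a circle makes every word a trigonometric polynomial. If that generator is used rarely, the degree is much smaller than the length. A word that is very close to $1$ at one parameter then takes every intermediate size at nearby parameters. For Theorem \ref{thm:A} we show that a small spectral gap produces an almost invariant set in which a whole range of distances is missing, and we contradict this. For Theorem \ref{thm:C} we use words of intermediate size to place one separated set at many scales at once.

Several ingredients are borrowed. Combining sublevel estimates with the Borel--Cantelli lemma goes back to \cite{KR}, and our deformation of a pair is a twist flow \cite{Gol}. Elements of prescribed size, aimed by conjugation, are the basis of \cite{Kup}. Accumulating entropy from many scales is in the spirit of \cite{BV}, and deducing a fine-scale gap from the mixing of rotations is in that of \cite{Var,LV}. We also use the multiplicity argument of \cite{SX}, Bourgain's regularisation of trees \cite{Bou} and, for Theorem \ref{thm:C} only, the product theorem of He and de Saxc\'e \cite{HdS}.

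\medskip
{\bf Organisation of the paper.}
Section \ref{sec:prelim} collects facts about word maps. Section \ref{sec:small} finds separated words in almost invariant sets. Section \ref{sec:missing} constructs the sets with missing distances, and Section \ref{sec:gap} rules them out. Section \ref{sec:cover} treats covering by short words. The three theorems are deduced in Section \ref{sec:cones}.

\section{Notation and preliminaries on word maps}\label{sec:prelim}

Until Section \ref{sec:cones} we assume that $G$ has trivial centre, so that $G\subset\SO(\fg)$ acts irreducibly on $V=\fg\otimes\mathbb C$. Let $d=\dim G$. We use the bi-invariant distance $\|g-h\|$ given by the Hilbert--Schmidt norm, which is equivalent to $d_G$. We write $|g|=\|g-1\|$, $B(t)=\{|g|\le t\}$, and $Z^{(t)}$ for the $t$-neighbourhood of $Z$. Norms of functions are $L^2$ norms. Generating sets are finite, symmetric and contain $1$. The positive constants $c,C$ may change from line to line and never depend on the scale. We have
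\begin{equation}\label{eq:basic}
 \dist(g,\mathbb C\cdot1)\ge c|g|,\qquad \|\pi(g)-1\|_{\rm op}\le C(\dim\pi)|g|
\end{equation}
for every unitary representation $\pi$. The first holds because $\dist(g,\mathbb C\cdot1)^2=|g|^2(d+\tr g)/2d$ and $-1\notin G$. The second holds because the root subalgebras $\mathfrak{su}(2)$ span $\fg$ and their weights are bounded by $\dim\pi$.

Let $\TT$ be the unit circle with normalised length. Let $T$ be a maximal torus and $\tau\colon\TT\to T$ the coroot of the highest root. Then $\tau(z)=\sum_{j=-2}^2z^jP_j$, where $P_{\pm2}=v_\pm v_\pm^*$ are orthogonal projections of rank one.

\begin{lem}\label{lem:remez}
{\rm(a)} If $f\ge0$ and $f^2$ is a non-zero trigonometric polynomial of degree at most $4K$, then for every arc $I\subseteq\TT$,
\[
 \big|\{z\in I: f(z)\le\lambda\sup\nolimits_If\}\big|\le C\lambda^{1/4K}|I|.
\]
{\rm(b)} For fixed $j$, a non-zero function $p$ on $G^j$ that is a polynomial of degree at most $n$ in the matrix entries satisfies $\nu^j\{|p|\le\lambda\sup|p|\}\le C\lambda^{c/n}$.
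\end{lem}

\begin{proof}
A trigonometric polynomial with $n$ terms satisfies $\sup_I|p|\le(C|I|/|E|)^{n-1}\sup_E|p|$ for measurable $E\subseteq I$ \cite{Naz}. This gives (a). A long enough product of conjugates of $\tau$ is a map $\TT^l\to G$ under which every point has a regular preimage. So $\nu$ is at most a constant times the image of Lebesgue measure. For (b), pull $p$ back to a torus and apply (a) one variable at a time.
\end{proof}

The next lemma is the estimate of \cite{KR}, for general $G$.

\begin{lem}\label{lem:KR}
For almost every $(a,b)\in G^2$, the elements $a$ and $bab^{-1}$ freely generate a dense subgroup, and there is $C$ such that $|w|\ge e^{-Cn^2}$ for every non-trivial reduced word $w$ of length $n$ in them.
\end{lem}

\begin{proof}
Almost surely $a$ generates a dense subgroup of a maximal torus. Only finitely many proper closed connected subgroups contain this torus, and each contains its conjugate by $b$ only for $b$ in a proper analytic set. This proves density.

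Map a free pair in $\SU(2)$ with entries in $\mathbb Q(i)$ into a root subgroup of $G$. In a Chevalley basis the images have entries in $\mathbb Q(i)$. Clearing denominators gives $\sup_{G^2}|w(a,b)|\ge e^{-Cn}$ for each non-trivial reduced word of length $n$. Now apply Lemma \ref{lem:remez}(b) to $|w(a,b)|^2$ and use the Borel--Cantelli lemma.
\end{proof}

Our statements are invariant under conjugation, so by Weyl's integration formula we may choose the tuple at random in $T\times G^{k-1}$. Put
\[
 S_1=\{1,g_1^{\pm1},g_2g_1^{\pm1}g_2^{-1}\},\qquad S_i=S_{i-1}\cup\{g_i^{\pm1}\}\quad(2\le i\le k).
\]
Then $S_k$ generates $\Gamma$, and for $i\ge 2$
\begin{equation}\label{eq:twist}
 \text{replacing $g_i$ by $g_i\tau(z)$ preserves the measure and does not change $S_{i-1}$.}
\end{equation}

Let $D$ be the dimension of the space of functions on $G$ given by polynomials of degree at most $2$ in the entries. A finite set $F\subset G$ is \emph{in general position} if the evaluations at any $D$ or fewer of its points are linearly independent on this space. A function in the space that vanishes at $D$ points of $F$ is then zero. In particular any $D$ points of $F$ span $\End(V)$. A dense subgroup contains arbitrarily large such sets in any open set, since each new point only has to avoid a proper analytic subset.

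Given unit vectors $p,q\in V$, call $U\subset G$ \emph{$(\rho,\delta)$-spread for $(p,q)$} if
\[
 |\langle up,q\rangle|\ge\rho\quad\text{and}\quad\|u^{-1}q\wedge u'^{-1}q\|\ge\rho\delta\qquad(u,u'\in U,\ u\ne u').
\]
The wedge of unit vectors has norm the sine of their angle, which is a metric on lines.

\begin{lem}\label{lem:spread}
Let $F$ be in general position with $|F|=2D$. There is $0<\rho\le1$ such that, for all $p,q$ and every finite $\delta$-separated $X\subset G$, the set $FX$ has a subset of size at least $|X|^{1/D}/4$ that is $(\rho,\delta)$-spread for $(p,q)$.
\end{lem}

\begin{proof}
Let $F'\subset F$ have $D$ elements. By compactness, $\max_{f\in F'}|\langle fp,q\rangle|\ge\rho$ for all unit $p,q$. If a matrix $M$ satisfies $Mf^{-1}q\wedge f^{-1}q=0$ for $f\in F'$, then it does so for all $f\in G$. The connected spanning set $Gq$ then lies in one eigenspace, so $M$ is scalar. By compactness and \eqref{eq:basic}, applied to $M=x'x^{-1}$, we may shrink $\rho$ so that
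\begin{equation}\label{eq:lines}
 \max_{f\in F'}\|(fx)^{-1}q\wedge(fx')^{-1}q\|\ge2\rho\|x-x'\|.
\end{equation}
For each $x\in X$, at least $D$ elements $f\in F$ satisfy $|\langle fxp,q\rangle|\ge\rho$. So one set $F'$ serves for all $x$ in a subset $X'$ of size at least $4^{-D}|X|$. For each $f\in F'$ choose a maximal $\rho\delta$-separated family among the lines $[(fx)^{-1}q]$, $x\in X'$. By \eqref{eq:lines} the product of their sizes is at least $|X'|$. Take the largest.
\end{proof}

For $g\in G$ put $g_z=g\tau(z)$. For $e=\pm1$, the top term of the Laurent polynomial $g_z^e$ is $z^2p_eq_e^*$, where $(p_1,q_1)=(gv_+,v_+)$ and $(p_{-1},q_{-1})=(v_-,gv_-)$. Given signs $e_1,\dots,e_K$ and $\bu,\bu'\in G^K$, set
\[
 w_\bu(z)=g_z^{e_K}u_K\cdots g_z^{e_1}u_1,\qquad f_{\bu,\bu'}(z)=\|w_\bu(z)-w_{\bu'}(z)\|.
\]
The trigonometric polynomial $f_{\bu,\bu'}^2$ has degree at most $4K$.

\begin{lem}\label{lem:top}
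Let $i$ be the first index with $u_i\ne u_i'$, and let $\rho\le1$. Suppose that $\|u_i^{-1}q_{e_i}\wedge u_i'^{-1}q_{e_i}\|\ge\rho\delta$ and that $|\langle u_jp_{e_{j-1}},q_{e_j}\rangle|\ge\rho$ for $j>i$. Then $\max_\TT f_{\bu,\bu'}\ge\rho^K\delta$.
\end{lem}

\begin{proof}
Cancel the common unitary factor on the right. The coefficient of $z^{2(K-i+1)}$ in the remaining difference is $p_{e_K}(\lambda u_i^{-1}q_{e_i}-\lambda'u_i'^{-1}q_{e_i})^*$ with $|\lambda|\ge\rho^{K-i}$. Its norm is at least $|\lambda|\rho\delta$, and a Fourier coefficient is bounded by the maximum.
\end{proof}

\section{Separated words in almost invariant sets}\label{sec:small}

A subset $A$ of a probability space $(\Omega,\omega)$ is \emph{$\eps$-invariant} under a set of transformations if $\omega(A)>0$ and $\omega(sA\triangle A)\le\eps\,\omega(A)$ for each $s$ in the set.

\begin{de}
Let $S$ generate a dense subgroup $H<G$, and let $1/2\le\beta<1$. We say that $S$ has \emph{property $\CE(\beta)$} if for every $\eta>0$ there are $\eps,c,N_0>0$ such that the following holds. Let $N\ge N_0$, let $H\curvearrowright(\Omega,\omega)$ preserve the measure, let $A$ be $\eps$-invariant under $S$, and let $B\subseteq A$ satisfy $\omega(B)\ge\eta\,\omega(A)$. Then $Xy\subseteq B$ for some $y\in\Omega$ and some $e^{-N}$-separated set $X\subseteq S^{\lceil N^\beta\rceil}$ with $|X|\ge e^{cN^\beta}$.
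\end{de}

\begin{lem}\label{lem:base}
Almost surely $S_1$ has property $\CE(1/2)$.
\end{lem}

\begin{proof}
Start at a uniform point $y\in A$ and apply $n$ independent random free generators or inverses, skipping any step that would leave $A$. The uniform measure on $A$ is stationary, and each step is skipped with probability at most $\eps$. So for some $y$, with probability at least $\eta-\sqrt\eps$, the walk ends in $B$ and skips at most $\sqrt\eps n$ steps.

Fix the set of skipped times. By Kesten's bound \cite{Kes}, the product of the other letters takes a given value with probability at most $(\sqrt3/2)^{n/2}$. For small $\eps$ there are at most $(2/\sqrt3)^{n/4}$ such sets of times. Hence at least $e^{cn}$ elements of $S_1^n$ send $y$ into $B$. By Lemma \ref{lem:KR} they are $e^{-N}$-separated when $n$ is a small multiple of $\sqrt N$.
\end{proof}

The next proposition concatenates such configurations. It is essential that $\eps$ does not depend on the number $K$ of factors. In this section and in Section \ref{sec:gap}, $K$ is even and $e_j=(-1)^{j-1}$.

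\begin{prop}\label{prop:peel}
Let $S$ have property $\CE(\beta)$, and let $g\in G$ and $\eta>0$. There are $\eps,c,\rho>0$ such that the following holds for large $N$, $n=\lceil N^\beta\rceil$ and all $K$. Let $H$ and an invertible transformation $\hat g$ preserve $(\Omega,\omega)$. Let $A$ be $\eps$-invariant under $S\cup\{\hat g\}$, and let $B\subseteq A$ satisfy $\omega(B)\ge\eta\,\omega(A)$. Then there are $x\in\Omega$ and $W\subseteq(S^{3n})^K$ with $|W|\ge e^{cKn}$ such that
\[
 \hat g^{e_K}u_K\cdots\hat g^{e_1}u_1x\in B\quad\text{and}\quad\max_\TT f_{\bu,\bu'}\ge\rho^Ke^{-N}
\]
for all distinct $\bu,\bu'\in W$.
\end{prop}

\begin{proof}
Fix $F\subset H$ in general position with $|F|\ge16D/\eta$, and let $\rho$ satisfy Lemma \ref{lem:spread} for all its subsets of size $2D$. Put $h_1=1$ and $h_{-1}=\hat g$. Say that $x$ \emph{branches with sign $e$ in} $Y\subseteq\Omega$ if $h_e^{-1}Uh_ex\subseteq Y$ for some $U\subseteq S^{3n}$ of size at least $e^{cn}$ that is $(\rho,e^{-N})$-spread for $(p_{-e},q_e)$.

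Let $B_0=B$, and let $B_{j+1}$ consist of the points of $B_j$ that branch with both signs in $B_j$. If $x\in B_K$, we can branch $K$ times from $x$ with alternating signs. The resulting sequences form the required $W$, by Lemma \ref{lem:top}.

Suppose then that $B_K=\emptyset$. Label each point of $B$ by a sign with which it fails to branch at the moment it is removed. For some $e$, the set $B^e$ of points labelled $e$ has measure at least $\eta\,\omega(A)/2$. If $\eps$ is small, then for each $f\in F$ we have $fy\in h_eB^e$ for a proportion at least $\eta/4$ of the points $y\in A$. So a proportion at least $\eta/8$ of the points have at least $\eta|F|/8\ge2D$ such $f$. Hence, for some $F'\subseteq F$ of size $2D$, the set $\{y\in A:F'y\subseteq h_eB^e\}$ has relative measure at least $2^{-|F|}\eta/8$ in $A$.

Apply $\CE(\beta)$ to this set. We get a point $y$ and an $e^{-N}$-separated $X\subseteq S^n$ with $|X|\ge e^{c'n}$ and $Y:=h_e^{-1}F'Xy\subseteq B^e$. Let $x=h_e^{-1}f_0x_0y$ be a point of $Y$ removed first, say $x\in B_j\smallsetminus B_{j+1}$. Then $Y\subseteq B_j$. Lemma \ref{lem:spread}, applied to $X(f_0x_0)^{-1}$, shows that $x$ branches with sign $e$ in $Y$, provided $c<c'/D$ and $N$ is large. This contradicts the label of $x$.
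\end{proof}

\begin{cor}\label{cor:tower}
Almost surely $S_i$ has property $\CE(1-2^{-i})$ for $1\le i\le k$.
\end{cor}

\begin{proof}
Call $g$ \emph{generic over $S$} if there is $C$ such that
\[
 f_{\bu,\bu'}(1)\ge e^{-CK^2n}\max_\TT f_{\bu,\bu'}\qquad\text{for all $n,K$ and $\bu,\bu'\in(S^n)^K$.}
\]
This is a Borel condition. There are at most $|S|^{2Kn}$ pairs $\bu,\bu'$, so Lemma \ref{lem:remez}(a) shows that $g\tau(z)$ is generic for every $g$ and almost every $z$. By \eqref{eq:twist}, almost surely each $g_i$ with $i\ge2$ is generic over $S_{i-1}$.

Let $S$ have $\CE(\beta)$ and let $g$ be generic over $S$. Apply Proposition \ref{prop:peel} to an action of $\langle S,g\rangle$, with $\hat g=g$ and $K=2\lfloor c'N^{(1-\beta)/2}\rfloor$ for a small $c'$. The elements $w_\bu(1)$, $\bu\in W$, have length at most $4Kn\le(2N)^{(1+\beta)/2}$. Their mutual distances are at least $e^{-3CK^2n}\rho^Ke^{-N}\ge e^{-2N}$. So $S\cup\{g^{\pm1}\}$ has $\CE((1+\beta)/2)$. Now induct from Lemma \ref{lem:base}.
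\end{proof}

\section{Small spectral gaps and missing distances}\label{sec:missing}

This section is deterministic. Let $S$ generate a dense subgroup. Constants depend only on $G$ and on a bound for $|S|$. In any unitary representation put $\CD(u)=\sum_{s\in S}\|su-u\|^2$. Let $\gamma(\pi)>0$ be the minimum of $\CD$ on the unit vectors of a non-trivial irreducible representation $\pi$. Let $\gamma(N)$ be the minimum of $\gamma(\pi)$ over $\dim\pi\le e^N$. We write $\psi_t$ for the multiple of $(1-|x|/t)_+$ with integral $1$.

\begin{lem}\label{lem:poincare}
For small $t$, every Borel $Z\subseteq G$ and every $u\ge0$ in $L^2(G)$,
\[
 \|u1_Z\|\le\big(\nu(Z^{(t)})^{1/2}+Ct\big)\|u\|+\big(\CD(u)/\gamma(C\log\tfrac1t)\big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\psi=\psi_t/\|\psi_t\|$ and $\tilde u(x)=\big(\int u(xy)^2\psi(y)^2dy\big)^{1/2}$. Then $\|\tilde u\|=\|u\|$ and $\|\tilde u1_{Z^{(t)}}\|\ge\|u1_Z\|$. The triangle inequality gives $\CD(\tilde u)\le\CD(u)$. Since $\tilde u(x)=\|u\cdot\psi(x^{-1}\,\cdot)\|$, it also gives $\|\nabla\tilde u\|\le C\|u\|/t$.

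So the part of $\tilde u$ with Laplace eigenvalues above $t^{-4}$ has norm at most $Ct\|u\|$. By Weyl's dimension formula, the rest involves representations of dimension at most $t^{-C}$. Its non-constant part is thus bounded by the last term in the statement. The constant part has norm at most $\nu(Z^{(t)})^{1/2}\|u\|$ on $Z^{(t)}$.
\end{proof}

\begin{lem}\label{lem:class}
Let $\kappa_h$ be the invariant probability measure on the conjugacy class of a small $h\ne1$, and let $j=d^2$. For $0<\lambda<1$,
\[
 \kappa_h^{*j}\le C\lambda^{-C}|h|^{-d}1_{B(j|h|)}\,\nu+\kappa',
\]
where the measure $\kappa'$ has mass at most $C\lambda^c$.
\end{lem}

\begin{proof}
Let $\Theta(x_1,\dots,x_j)=y_1\cdots y_j$ with $y_i=x_ihx_i^{-1}$. In the right-invariant trivialisation,
\[
 d\Theta\,d\Theta^*=\sum_ik_i(1-h)(1-h)^*k_i^{-1},\qquad k_i=y_1\cdots y_{i-1}x_i.
\]
The $k_i$ can be prescribed freely. When they form a fixed basis of $\End(\fg)$, the sum is at least $c|h|^2$. So $J=|h|^{-2d}\det(d\Theta\,d\Theta^*)$ is a polynomial of bounded degree with $\sup J\ge c$. By Lemma \ref{lem:remez}(b), $\{J<\lambda\}$ has measure at most $C\lambda^c$.

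The maps $|h|^{-1}\log\Theta\colon G^j\to\fg$ are uniformly bounded in $C^2$. Cover $\{J\ge\lambda\}$ by $C\lambda^{-C}$ balls of radius $c\lambda$. By the implicit function theorem, the image of Haar measure on each ball under $|h|^{-1}\log\Theta$ has density at most $C\lambda^{-C}$.
\end{proof}

In the next statement $G$ acts on $G^r$ diagonally by left multiplication.

\begin{prop}\label{prop:missing}
There are $0<c_1<1/2$, $C_1$ and $r\in\mathbb N$ with the following property. Fix an integer $M\ge C_1$, let $N$ be large and put $L=N/M$. Suppose that $\pi$ is irreducible, $e^{N-1}\le\dim\pi\le e^N$, and
\[
 \eps:=\gamma(\pi)\le c_1\gamma(C_1L).
\]
Then there are an integer $1\le i<2M$ and a function $\Psi\ge0$ on $G^r$ with $\|\Psi\|=1$ and $\CD(\Psi)\le C_1\eps$ such that
\begin{equation}\label{eq:window}
 \Psi(\bx)\Psi(h\bx)=0\quad\text{whenever}\quad e^{-(i+2c_1)L}\le|h|\le e^{-(i+c_1)L}.
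\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a function that is sparse at one scale.}
We may assume $\eps\le1$. Let $\mu$ be the average of the point mass at $1$ and the uniform measure on $S$. Convolution by $\mu$ is a positive semidefinite contraction, and $\langle u-\mu*u,u\rangle=\CD(u)/4|S|$. Put $n=\lceil N/4\eps\rceil$ and $f_i=\mu^{*n}*\psi_{e^{-iL}}$.

We have $\|f_1\|^2\le Ce^{dL}$. On the other hand, Plancherel's formula and \eqref{eq:basic} give
\[
 \|f_{2M}\|^2\ge\tfrac14(\dim\pi)(1-\eps/4|S|)^{2n}\ge ce^{N/2}.
\]
If $M\ge8d$, some $1\le i<2M$ therefore has $\|f_{i+1}\|^2\ge e^{L/8}\|f_i\|^2$. Set $\delta=e^{-iL}$, $\delta'=\delta e^{-L}$ and $f=f_{i+1}/\|f_{i+1}\|$.

The sequence $\|\mu^{*l}*\psi_{\delta'}\|^2$ is log-convex in $l$ and lies in $[1,e^{3dN}]$. Hence $\|\mu*f\|^2\ge e^{-3dN/n}$, and so $\CD(f)\le C\eps$.

By a covering argument, doubling $t$ multiplies the norm of $x\mapsto\mu^{*n}(xB(t))$ by at most $C$. This has two consequences. First,
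\begin{equation}\label{eq:sparse}
 \|1_{B(2d^2\delta)}*f\|\le C\delta^de^{-L/16}.
\end{equation}
Second, a suitable multiple $f^*$ of $\mu^{*n}(xB(2\delta'))$ satisfies $\|f^*\|\le C$ and
\begin{equation}\label{eq:smooth}
 |f(hx)-f(x)|\le(|h|/\delta')f^*(x)\qquad(|h|\le\delta').
\end{equation}
In particular $\varphi(h)=\int f(hx)f(x)\,dx\ge0$ is $C/\delta'$-Lipschitz.

Put $\sigma=\delta e^{-L/32d}$ and let $\sigma\le|h|\le2\delta$. Convolution by $\kappa_h$ is a normal operator, so $\int\varphi\,d\kappa_h\le\|\kappa_h^{*j}*f\|^{1/j}$. By Lemma \ref{lem:class} and \eqref{eq:sparse}, $\|\kappa_h^{*j}*f\|\le C\lambda^{-C}e^{-L/32}+C\lambda^c$. Taking $\lambda$ to be a small power of $e^{-L}$ gives
\begin{equation}\label{eq:classavg}
 \int\varphi\,d\kappa_h\le\alpha^2\qquad(\sigma\le|h|\le2\delta),
\end{equation}
where $\alpha=e^{-c_2L}$ for a constant $0<c_2\le1/2$. Let $r=\lceil(d+1)/c_2\rceil$.

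\medskip
\emph{Step 2: a random pair of nearby points.}
On $G^r$ put
\[
 P(\bx)=\prod_{l=1}^rf(x_l)^2,\qquad m_t(\bx)=\int_{B(t)}P(h\bx)\,dh.
\]
Choose $(\by,h_1,h_2)\in G^r\times B(\delta)^2$ with probability density
\[
 Q=\frac{P(h_1\by)P(h_2\by)}{\nu(B(\delta))\,m_\delta(\by)}.
\]
For $l=1,2$, the element $h_l$ is uniform in $B(\delta)$, and $h_l\by$ is independent of it with density $P$. Let $q$ be the density of $h=h_2h_1^{-1}$.

Let $G$ act on $\by$ by translation and on $h_1,h_2,h$ by conjugation. The map $u\mapsto u\otimes u/\|u\|$ on a Hilbert space is $3$-Lipschitz. Applying it to $u(\cdot)=\sqrt{P(\cdot\,\by)}\in L^2(B(\delta))$ gives $\CD(\sqrt Q)\le9\CD(\sqrt P)\le C\eps$. Taking images of measures does not increase the Hellinger distance, so $\CD(\sqrt q)\le C\eps$. We claim that
\begin{equation}\label{eq:close}
 \mathbb P(|h|>\sigma)\le1/100.
\end{equation}

Call $\bx$ \emph{regular} if $f^*(x_l)\le Lf(x_l)$ for all $l$. The other points have $P$-mass at most $Cr/L^2$. If $h_1\by$ is regular, \eqref{eq:smooth} gives $P\ge4^{-r}P(h_1\by)$ on $B(\delta'/2L)h_1\by$, and so $m_\delta(\by)\ge c(\delta'/L)^dP(h_1\by)$. When both $h_1\by$ and $h_2\by$ are regular, we therefore have
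\[
 Q\le C(L/\delta\delta')^d\sqrt{P(h_1\by)P(h_2\by)}.
\]
The integral of the square root over $\by$ is $\varphi(h)^r$. Thus
\[
 \mathbb P(\varphi(h)<\alpha)\le Cr/L^2+CL^de^{dL}\alpha^r=o(1).
\]

For $\sigma\le|h|\le2\delta$, put $u_h(x)=\sqrt{q(xhx^{-1})}$ and $Z_h=\{x:\varphi(xhx^{-1})\ge\alpha\}$. On the $e^{-2L}$-neighbourhood of $Z_h$ we have $\varphi(xhx^{-1})\ge\alpha-Ce^{-L}\ge\alpha/2$. By \eqref{eq:classavg}, this neighbourhood has measure at most $2\alpha$. Lemma \ref{lem:poincare} gives
\[
 \|u_h1_{Z_h}\|^2\le o(1)\|u_h\|^2+2\CD(u_h)/\gamma(C_1L).
\]
Integrating over these $h$ with respect to $\nu$,
\[
 \mathbb P\big(|h|>\sigma,\ \varphi(h)\ge\alpha\big)\le o(1)+2\CD(\sqrt q)/\gamma(C_1L)\le o(1)+Cc_1.
\]
This proves \eqref{eq:close} for small $c_1$.

\medskip
\emph{Step 3: removing the exceptional pairs.}
Write $\bx=h_1\by$. Given $\by$ and $h_1$, the probability that $|h|\le\sigma$ is at most $m_\sigma(\bx)/m_\delta(\by)$. By \eqref{eq:close}, this ratio is at least $9/10$ with probability at least $9/10$. For a small constant $c_3$, we have $|h_1|\le(1-2c_3)\delta$ with probability at least $1/2$, and then $m_\delta(\by)\ge m_{2c_3\delta}(\bx)$. So $\Omega_0=\{m_\sigma\ge\frac9{10}m_{2c_3\delta}\}$ has $P$-mass at least $2/5$. Define
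\[
 \Psi=\big(\sqrt{2m_{2\sigma}}-\sqrt{m_{c_3\delta}}\big)_+,\qquad Y=\{\Psi>0\}.
\]
On $B(\sigma)\Omega_0$ we have $m_{2\sigma}\ge\frac9{10}m_{c_3\delta}$. Hence $\Psi(\bx)^2\ge c\int_{B(\sigma)}(P1_{\Omega_0})(h\bx)\,dh$ everywhere, and $\|\Psi\|^2\ge c\sigma^d$.

Suppose that $\bx,h\bx\in Y$ with $4\sigma<|h|\le c_3\delta/2$. Then
\[
 m_{2\sigma}(\bx)+m_{2\sigma}(h\bx)\le m_{c_3\delta}(\bx)<2m_{2\sigma}(\bx),
\]
and the same holds with $\bx$ and $h\bx$ exchanged, which is absurd. This gives \eqref{eq:window} if $c_1\le1/100d$.

It also shows that, for every $\bx$ and $s\in S$, the set $\{h\in B(c_3\delta):h\bx\in Y\cup sY\}$ is covered by $C$ balls of radius $4\sigma$. By the triangle inequality and Fubini's theorem,
\[
 \|s\Psi-\Psi\|^2\le C\int_{Y\cup sY}\int_{B(c_3\delta)}\big|s\sqrt P-\sqrt P\big|^2(h\bx)\,dh\,d\bx\le C\sigma^d\eps.
\]
Normalising $\Psi$ completes the proof.
\end{proof}

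\section{The spectral gap of a generic tuple}\label{sec:gap}

\begin{thm}\label{thm:gap}
Let $S$ have property $\CE(\beta)$ and let $g\in G$. For almost every $z\in\TT$, the set $S\cup\{g_z^{\pm1}\}$ satisfies
\[
 \liminf_{N\to\infty}\gamma(N)\,N^{1-\beta}\log N>0.
\]
\end{thm}

\begin{proof}
Fix $M\ge2C_1$ with $(M/2C_1)^{1-\beta}\ge1/c_1$, and write $L=N/M$. Let $\theta>0$ be small. For $N\in\mathbb N$ and $1\le i<2M$, let $E_{N,i}$ be the set of $z$ for which there is a unit vector $\Psi_z\ge0$ in $L^2(G^r)$ satisfying \eqref{eq:window} and
\[
 \CD(\Psi_z)\le\theta/(N^{1-\beta}\log N)
\]
with respect to $S\cup\{g_z^{\pm1}\}$.

Suppose the conclusion fails at $z$. Then there are infinitely many integers $N$ at which $\gamma(N)N^{1-\beta}\log N$ is smaller than all its earlier values, and it tends to $0$ along them. For such $N$, the minimum $\gamma(N)$ is attained in dimension greater than $e^{N-1}$, and $\gamma(N)\le c_1\gamma(C_1L)$ by the choice of $M$. By Proposition \ref{prop:missing}, $z$ lies in infinitely many of the $E_{N,i}$. So it suffices to show that $E=E_{N,i}$ has outer measure at most $N^{-2}$ for large $N$. Suppose it does not.

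\medskip
\emph{Sample parameters.}
By repeated halving, choose closed arcs $\TT=I_0\supset I_1\supset\cdots$ with $|I_m|=2^{-m}$, in each of which $E$ has relative outer measure at least $N^{-2}$. Let $z_0$ be their common point. Let $K=2\lceil C_2N^{1-\beta}\rceil$ with $C_2$ large. Greedily choose $Z_m\subset E\cap I_m$ consisting of $8K+1$ points at mutual distances at least $N^{-4}2^{-m}$.

Put $\xi=c_1/6M$, $m_0=0$ and $m_{j+1}=m_j+\max(1,\lfloor\xi m_j\rfloor)$, stopping at the first $m_j\ge10N$. The set $Z=\bigcup_jZ_{m_j}$ has at most $CK\log N$ elements.

\medskip
\emph{Words compatible with all samples.}
Let $\Omega=\prod_{z\in Z}G^r$. Let $\langle S\rangle$ act diagonally, and let $\hat g$ act by $g_z$ on the factor $z$. The energy $\CD$ is subadditive under tensor products of non-negative unit vectors. So $\bigotimes_z\Psi_z$ has energy at most $CC_2\theta$. By the Cauchy--Schwarz inequality and the layer-cake formula, one of its superlevel sets $A$ is $C\sqrt{C_2\theta}$-invariant.

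We choose $\theta$ after $C_2$, small enough for Proposition \ref{prop:peel} to apply with $B=A$ and with $L/2$ in place of $N$. For large $C_2$ it gives $|W|\ge e^{4dN}$. By the pigeonhole principle there are distinct $\bu,\bu'\in W$ such that $f=f_{\bu,\bu'}$ satisfies
\[
 f(z_0)\le e^{-3N},\qquad\max_\TT f\ge\rho^Ke^{-L/2}\ge e^{-L}.
\]
For each $z\in Z$, both $w_\bu(z)$ and $w_{\bu'}(z)$ send one point of $G^r$ into $\{\Psi_z>0\}$. So by \eqref{eq:window},
\begin{equation}\label{eq:avoid}
 -\log f(z)\notin[(i+c_1)L,(i+2c_1)L]\qquad(z\in Z).
\end{equation}

\emph{An intermediate value.}
The function $p=z^{4K}f^2$ extends to a polynomial of degree at most $8K$. Put
\[
 J(m)=-\tfrac12\log\max\{|p(z)|:z\in\mathbb C,\ |z-z_0|\le2\pi2^{-m}\}.
\]
This is increasing, and concave by the three circles theorem. The degree bound gives $-CK\le J(0)\le L$, $J(m+1)\le J(m)+CK$ and $J(10N)\ge2N$. Lagrange interpolation gives
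\[
 J(m)\le-\log\max_{Z_m}f\le J(m)+CK\log N=J(m)+o(L).
\]
Let $j$ be the last index with $J(m_j)<(i+c_1)L$. By concavity,
\[
 J(m_{j+1})-J(m_j)\le\max\big\{CK,\ \xi\,(J(m_j)-J(0))\big\}\le c_1L/2.
\]
Hence the point of $Z_{m_{j+1}}$ at which $f$ is largest contradicts \eqref{eq:avoid}.
\end{proof}

\section{Covering by short words}\label{sec:cover}

For $S$ generating a dense subgroup, let $\Delta(N)$ be the least $n$ such that $S^n$ is $2^{-N}$-dense. Here $N$ and $L$ are positive integers, and how large $N$ has to be may depend on $S$. We first show that short words of all sizes amplify any separated set.

\begin{prop}\label{prop:stack}
Let $N$ be large and $N^{0.46}\le L\le3N^{5/6}$. Let $X\subseteq S^\ell$ be $2^{-N}$-separated, with $N^{0.6}\le\log_2|X|\le N$. Suppose that for each integer $j$ with $N/4\le jL\le N/2$ there is $r_j\in S^\ell$ with $2^{-(j+1)L}\le|r_j|\le2^{-jL}$. Then the words of length at most
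\[
 CN\,\frac{\ell+\Delta(L)}{\log_2|X|}
\]
include $2^{cN}$ elements that are $2^{-4N}$-separated. Here $c$ and $C$ depend only on $G$.
\end{prop}

\begin{proof}
\emph{Step 1: scaled copies.}
Fix $F\subset\langle S\rangle$ in general position with $|F|=D$. Give powers of $G$ the maximum metric. Let $\mathcal J$ be the set of indices $j$ in the statement, and define
\[
 \Phi_j\colon G\to G^F,\qquad\Phi_j(x)=(xfr_jf^{-1}x^{-1})_{f\in F}.
\]
Write $r_j=1+\ad\xi+O(|r_j|^2)$ and $y=x'^{-1}x$. The $f$-coordinates of $\Phi_j(x)$ and $\Phi_j(x')$ are at distance $\|\ad((y-1)f\xi)\|+O(|y||r_j|^2)$. Since $F$ spans $\End(V)$, the maximum over $f$ is comparable to $|y||r_j|$. For large $N$, therefore,
\begin{equation}\label{eq:scale}
 2^{-(j+2)L}\|x-x'\|\le\|\Phi_j(x)-\Phi_j(x')\|\le2^{-(j-1)L}\|x-x'\|.
\end{equation}

\emph{Step 2: regularisation.}
A \emph{cube of level $i$} is a dyadic cube of side $2^{-iL}$ in $\End(\fg)=\mathbb R^{d^2}$. At level $I=\lceil N/L\rceil+1$, each cube contains at most one point of $X$. Keep only the most populated cube of level $0$ and, successively at each level, the most populated of the $2^{d^2}$ parity classes of cubes. Points in different cubes of level $i$ are now at least $2^{-iL}$ apart.

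Next, for $i=I,\dots,1$, sort the cubes of level $i-1$ by the integer part of the binary logarithm of their number of occupied children. Keep the most populated class, and trim its cubes to exactly $2^{b_i}$ children each. Here $0\le b_i\le\Lambda:=d^2L$. Set $b_i=0$ for other $i$. In total we lose a factor $L^{O(I)}$, so $b:=\sum b_i\ge\frac12\log_2|X|$.

\medskip
\emph{Step 3: choice of scales.}
Let $R=\lfloor N/b\rfloor$, so that $N/2\le Rb\le N\le\Lambda|\mathcal J|$. Choose $j_1,\dots,j_R\in\mathcal J$ independently and uniformly, and put $\sigma_l=\sum_sb_{l-j_s}$. Then $\sum_l\sigma_l=Rb$ and
\[
 \mathbb E\sum_l\sigma_l^2\le Rb\Lambda+R^2b^2/|\mathcal J|\le2Rb\Lambda.
\]
Since $\min(\sigma,\Lambda)\ge\sigma-\sigma^2/4\Lambda$, some choice has $\sum_l\min(\sigma_l,\Lambda)\ge N/4$. Fix it, and choose integers $0\le b_{s,i}\le b_i$ with
\[
 \sum_sb_{s,l-j_s}=\min(\sigma_l,\lfloor L/16\rfloor)\qquad\text{for all }l.
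\]
Prune the regularised set to a subset $X_s$ with branching numbers $2^{b_{s,i}}$. The Cartesian product $\mathbf X=\prod_s\Phi_{j_s}(X_s)$ has at least $2^{cN}$ points, with mutual distances in $[2^{-2N},1]$. Moreover:
\begin{itemize}
\item[$(*)$] the points of $\mathbf X$ within $2^{-lL}$ of a given point of $\mathbf X$ fall into at most $2^{L/2}$ classes of diameter at most $2^{-(l+3)L}$.
\end{itemize}
Indeed, by \eqref{eq:scale} the $s$-th coordinates of these points come from one cube of level $l-j_s-3$. Classify them by their cubes of level $l-j_s+5$. Each of the eight levels contributes a factor at most $2^{L/16}$.

\medskip
\emph{Step 4: random conjugation.}
Choose $R$ independent Haar random elements and round them, with error at most $2^{-L}$, to $a_1,\dots,a_R\in S^{\Delta(L)}$. Embed $G$ diagonally in $G^F$ and define the $R$-Lipschitz map
\[
 \Pi\colon\mathbf X\to G^F,\qquad\Pi(\bx)=a_1x_1a_1^{-1}\cdots a_Rx_Ra_R^{-1}.
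\]
We claim that, if $\|\bx-\bx'\|=\delta>0$, then
\begin{equation}\label{eq:collide}
 \mathbb P\big(\|\Pi\bx-\Pi\bx'\|\le2^{1-L}\delta\big)\le C2^{-L}.
\end{equation}

Choose $s$ and a coordinate $f$ at which the distance is attained, and condition on all $a_{s'}$ with $s'\ne s$. In this coordinate the two products are $uyv$ and $u'y'v'$, where only the $s$-th factors $y,y'$ are random. Put $w=u'^{-1}u$. Then $\|wy-yw\|\le2|w||y|\le2R\delta2^{-N/4}\le2^{-L}\delta$. So the event in \eqref{eq:collide} places $y'^{-1}y$ within $3\cdot2^{-L}\delta$ of the fixed element $v'v^{-1}w^{-1}$.

Now $y'^{-1}y=a_sha_s^{-1}$ for a fixed $h$ with $|h|=\delta$. Undoing the rounding, a Haar random conjugate of $(h-1)/\delta$ lies in a fixed ball of radius $5\cdot2^{-L}$. The orbit of this matrix is connected and its average is scalar, so by \eqref{eq:basic} it has diameter at least $c$. A ball of that radius meeting the orbit thus has $c2^L$ disjoint conjugates. This proves \eqref{eq:collide}.

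Fix $\bx$. For each $0\le l\le2N/L$, split the points at distance in $(2^{-(l+1)L},2^{-lL}]$ from $\bx$ according to $(*)$, and apply \eqref{eq:collide} to one point of each class. With probability at least $1-CN2^{-L/2}\ge1/2$, every $\bx'\ne\bx$ then satisfies, for its value of $l$,
\[
 \|\Pi\bx-\Pi\bx'\|\ge2\cdot2^{-(l+2)L}-R2^{-(l+3)L}\ge2^{-3N}.
\]
So for some choice of the $a_s$, the set $\Pi(\mathbf X)$ has a $2^{-3N}$-separated subset of size at least $|\mathbf X|/2$. One of its $D$ coordinate projections has a $2^{-4N}$-separated subset of size at least $(|\mathbf X|/2)^{1/D}$. These elements have length at most $CR(\ell+\Delta(L))$.
\end{proof}

Put $\vartheta(N)=\max_{1\le L\le N}\Delta(L)/L$.

\begin{prop}\label{prop:growth}
There are $c,C$ depending only on $G$ such that almost surely, for $S=S_2$ and all large $N$, the words of length at most
\[
 \ell(N):=\big\lceil C\big(N+N^{5/6}\vartheta(N/2)\big)\big\rceil
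\]
include $2^{cN}$ elements that are $2^{-4N}$-separated.
\end{prop}

\begin{proof}
Fix $(g_1,g_2)\in T\times G$ satisfying Lemma \ref{lem:KR}, and put $g=g_2$. By \eqref{eq:twist} it suffices to treat $S_1\cup\{g_z^{\pm1}\}$ for almost every $z$.

Let $m=\lfloor N^{1/3}\rfloor$. Lemma \ref{lem:spread}, applied to $S_1^m$, gives $U\subseteq S_1^{2m}$ with $|U|\ge2^{m/D}$ that is $(\rho,e^{-O(m^2)})$-spread for $(p_1,q_1)$. Take all signs equal to $+1$. For $K\le N/m$ and $\bu\in U^K$, the word $w_\bu$ has length at most $3Km$. Let $\mathcal F_K$ be the family of the functions $f_{\bu,\bu'}$ with $\bu\ne\bu'$ in $U^K$. By Lemma \ref{lem:top}, each has maximum at least $e^{-O(N^{2/3})}>2^{-N/4}$.

Let $E_K$ be the set of $z$ at which some $f\in\mathcal F_K$ is smaller than $2^{-N}$. By Lemma \ref{lem:remez}(a),
\[
 |E_K|\le C\,5^{4Km}\,2^{-3N/16K}\le e^{-\sqrt N}\qquad\text{if }K\le N^{0.3}.
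\]

For $N^{0.3}<K\le N/m$ put $L=K\lceil N^{1/6}\rceil$. For $N/4\le jL\le N/2$, let $E_{K,j}$ be the set of $z\in E_K$ at which no $f\in\mathcal F_K$ takes a value in $[2^{-(j+1)L},2^{-jL}]$. It is covered by the components of the sets $\{f<2^{-jL}\}$, $f\in\mathcal F_K$. Such a component $I$ is a proper arc, $\sup_If=2^{-jL}$, and $f\le2^{-L}\sup_If$ on $E_{K,j}\cap I$. So $|E_{K,j}\cap I|\le C2^{-L/4K}|I|$ by Lemma \ref{lem:remez}(a). A minimal subcover by arcs has multiplicity at most $2$, whence
\[
 |E_{K,j}|\le C2^{-N^{1/6}/4}.
\]

By the Borel--Cantelli lemma, for almost every $z$ and all large $N$, the point $z$ lies in no $E_{K,j}$ and in no $E_K$ with $K\le N^{0.3}$. If $z\notin E_K$ for $K=\lfloor N/m\rfloor$, then the elements $w_\bu(z)$, $\bu\in U^K$, prove the statement.

Otherwise let $K$ be least with $z\in E_K$. The elements $w_\bu(z)$, $\bu\in U^{K-1}$, are $2^{-N}$-separated. Choose among them a set $X$ with $Km/2D\le\log_2|X|\le N$. Since $z\notin E_{K,j}$, some $w_\bu(z)w_{\bu'}(z)^{-1}$ serves as $r_j$. Proposition \ref{prop:stack} applies with $\ell=6Km$, and it gives the stated length because $L/Km\le3N^{-1/6}$.
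\end{proof}

Write $\CN(A,t)$ for the least number of $t$-balls that cover $A$. The following is \cite[Theorem 1.2]{HdS} for our group $G$.

\begin{thm}[He--de Saxc\'e]\label{thm:HdS}
There is a neighbourhood $\mathcal U$ of $1$ such that for every $\kappa>0$ there is $\eps>0$ with the following property for all small $\delta$. Let $A\subseteq\mathcal U$ satisfy $\CN(A,\delta)\le\delta^{-d+\kappa}$ and $\CN(A,t)\ge\delta^\eps t^{-\kappa}$ for all $t\ge\delta$. Suppose that $A$ is not contained in the $\delta^\eps$-neighbourhood of a proper closed connected subgroup. Then $\CN(AAA,\delta)\ge\delta^{-\eps}\CN(A,\delta)$.
\end{thm}

\begin{cor}\label{cor:cover}
Almost surely $\limsup_N\Delta(N)/N\le C(G)$ for $S=S_2$.
\end{cor}

\begin{proof}
Let $\delta=2^{-N}$. Covering $G$ by small sets and translating shows that $\CN(S^{2n}\cap\mathcal U,t)\ge c\,\CN(S^n,t)$. By Proposition \ref{prop:growth}, used at all scales up to $N$, the sets $S^n\cap\mathcal U$ with $n\ge2\ell(N)$ satisfy the lower bound in Theorem \ref{thm:HdS}, for some $\kappa=\kappa(G)\le1/20$. They also contain a fixed set spanning $\End(V)$. Small perturbations of this set still span, so they lie in no proper closed connected subgroup.

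Apply the theorem repeatedly. After a number of steps depending only on $G$, we obtain $A\subseteq S^{C\ell(N)}$ with $\CN(A,\delta)\ge\delta^{-d+1/20}$.

Let $u$ be the uniform probability density on $A^{(\delta)}$, so that $\|u\|^2\le\delta^{-1/10}$. With $\check u(x)=u(x^{-1})$ and $M_\pi=\pi(u)\pi(u)^*$ we have
\[
 u*\check u*u*\check u(h)=\sum_\pi(\dim\pi)\tr\big(\pi(h)^{-1}M_\pi^2\big),\qquad\sum_\pi(\dim\pi)\tr M_\pi=\|u\|^2.
\]
As $\|M_\pi\|_{\rm op}\le\|u\|^2/\dim\pi$, the terms with $\dim\pi>4\delta^{-1/5}$ contribute at most $1/4$ in absolute value. For $|h|\le\delta^{1/3}$ the other terms have non-negative real part by \eqref{eq:basic}, and the trivial representation contributes $1$. Hence $B(\delta^{1/3})$ lies within $4\delta$ of $S^{4C\ell(N)}$.

Using this with $N+2$ in place of $N$ gives, for large $N$,
\[
 \Delta(N)\le\Delta(\lfloor N/2\rfloor)+CN+CN^{5/6}\vartheta(N-1).
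\]
So $\Delta(N)/N\le\frac23\vartheta(N-1)+C$, and $\vartheta$ is bounded. The last term above is then $o(N)$, and $\limsup\Delta(N)/N\le2C$.
\end{proof}

\section{Applications to the level sets of warped cones}\label{sec:cones}

We now allow $G$ to have a centre, of order $n_0$, and write $\bar G$ for the adjoint group. Again $S=\{1,g_1^{\pm1},\dots,g_k^{\pm1}\}$. Since $S\subseteq S_k\subseteq S^3$, passing between $S$ and $S_k$ only changes constants.

As in \cite{Vig}, partition $G$ into the Voronoi cells of the vertices of $\CG_t$. They have radius at most $1/t$ and comparable measures. If $A$ is the union of the cells of a set of vertices $W$, then $SA$ and $A^{(1/t)}$ are covered by the cells of $W\cup\partial W$. In particular
\begin{equation}\label{eq:graph}
 \CD(1_A)=\sum_{s\in S}\nu(sA\triangle A)\le C\,\frac{|\partial W|}{|W|}\,\nu(A).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
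By Corollary \ref{cor:tower}, almost surely the image of $S_{k-1}$ in $\bar G$ has property $\CE(1-2^{1-k})$. The conclusion of Theorem \ref{thm:gap} is a Borel condition on the tuple. So \eqref{eq:twist} and Fubini's theorem give $\gamma(N)\ge cN^{-2^{1-k}}/\log N$ for $\bar G$.

If $v$ is a unit vector in a non-trivial irreducible representation $\pi$ of $G$, then $vv^*-1/\dim\pi$ has squared norm at least $1/2$ and energy at most $4\CD(v)$. It lies in a sum of non-trivial irreducible representations of $\bar G$ of dimension at most $(\dim\pi)^2$. So the same bound holds for $G$.

Let $W$ contain at most half of the vertices. We may assume $|\partial W|\le|W|/2$, and then $\nu(A^{(1/t)})\le1-c$. Lemma \ref{lem:poincare} holds for $G$ with the distance $d_G$, by the same proof. With $u=1_A$ and $Z=A$ it gives $\CD(1_A)\ge c\,\gamma(C\log t)\,\nu(A)$. Now apply \eqref{eq:graph}.
\end{proof}

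\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\bar A$ be the image of $A$ in $\bar G$, and let $N=\log t-C$ with $C$ large. An $e^{-N}$-separated subset of $\bar A$ has at most $|W|$ points. Apply property $\CE(1-2^{-k})$ to the action on $\bar G$, with $B=\bar A$. If $|W|<\exp(cN^{1-2^{-k}})$, then $\bar A$ is not $\eps$-invariant under $S_k$. Hence $A$ is not $\eps/n_0$-invariant, and \eqref{eq:graph} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For $\bar G$ the density statement is Corollary \ref{cor:cover}. Every $g\in G$ is of the form $h^{n_0}$. If a word $w$ approximates $h$ up to a central element, then $w^{n_0}$ approximates $g$ with at most $n_0$ times the error. So the statement holds for $G$.

Given vertices $y,y'$, choose a word $s_n\cdots s_1$ with $n\le C\log t$ that is within $1/t$ of $y'y^{-1}$. Vertices nearest to the points $s_j\cdots s_1y$ form a path in $\CG_t$ from $y$ to $y'$ or to a neighbour of $y'$. Thus $\diam\CG_t\le C\log t+1$. The lower bound holds because $\CG_t$ has bounded degree and at least $ct^d$ vertices.
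\end{proof}

\begin{thebibliography}{HRC02}

\bibitem[BdS16]{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. 205 (2016).

\bibitem[Bou10]{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem[BG08]{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\SU(2)$}, Invent. Math. 171 (2008).

\bibitem[BV19]{BV} E. Breuillard and P. Varj\'u, \emph{On the dimension of Bernoulli convolutions}, Ann. Probab. 47 (2019).

\bibitem[Fis06]{Fis} D. Fisher, \emph{$\mathrm{Out}(F_n)$ and the spectral gap conjecture}, Int. Math. Res. Not. (2006).

\bibitem[GJS99]{GJS} A. Gamburd, D. Jakobson and P. Sarnak, \emph{Spectra of elements in the group ring of $\SU(2)$}, J. Eur. Math. Soc. 1 (1999).

\bibitem[Gol86]{Gol} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

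\bibitem[HRC02]{HRC} A. Harrow, B. Recht and I. Chuang, \emph{Efficient discrete approximations of quantum gates}, J. Math. Phys. 43 (2002).

\bibitem[HdS18]{HdS} W. He and N. de Saxc\'e, \emph{Sum-product for real Lie groups}, arXiv:1806.06375.

\bibitem[KR01]{KR} V. Kaloshin and I. Rodnianski, \emph{Diophantine properties of elements of $\SO(3)$}, Geom. Funct. Anal. 11 (2001).

\bibitem[Kes59]{Kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem[Kup23]{Kup} G. Kuperberg, \emph{Breaking the cubic barrier in the Solovay--Kitaev algorithm}, arXiv:2306.13158.

\bibitem[LVZ20]{LVZ} K. Li, F. Vigolo and J. Zhang, \emph{Asymptotic expansion in measure and strong ergodicity}, arXiv:2005.05697.

\bibitem[LV16]{LV} E. Lindenstrauss and P. Varj\'u, \emph{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. 165 (2016).

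\bibitem[Naz94]{Naz} F. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994).

\bibitem[PS26]{PS} O. Pikhurko and K. Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $\SU(2)$}, arXiv:2603.17869.

\bibitem[Roe05]{Roe} J. Roe, \emph{Warped cones and property A}, Geom. Topol. 9 (2005).

\bibitem[SX91]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[Saw17]{Saw} D. Sawicki, \emph{Super-expanders and warped cones}, arXiv:1704.03865.

\bibitem[Var13]{Var} P. Varj\'u, \emph{Random walks in compact groups}, Doc. Math. 18 (2013).

\bibitem[Vig16]{Vig} F. Vigolo, \emph{Measure expanding actions, expanders and warped cones}, arXiv:1610.05837.

\bibitem[Yeh26]{Yeh} G. Yehuda, \emph{Improved almost laws for $\SO(3)$}, arXiv:2607.15811.

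\end{thebibliography}

\end{document}
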